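\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cL}{\mathscr{L}}

\title{KPZ equation from non-simple open exclusion in the maximal current phase}
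\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two results for weakly asymmetric exclusion processes on an interval, with arbitrary finite-range jump rates and arbitrary local reservoir dynamics. The first is that, in the maximal current phase, the height function converges to the KPZ equation with Dirichlet boundary conditions for its Cole-Hopf transform. No regularity of the initial configuration is required. The second is that the steady states converge to the unique stationary law of this equation. Earlier derivations of the open KPZ equation tune the reservoirs to the triple point of the phase diagram and, for non-simple jumps, also tune the asymmetry. Our only hypothesis is a pair of strict inequalities, so it holds on an open set of non-integrable models. The proof corrects the Cole-Hopf transform by deterministic functions of the configuration. It uses neither entropy estimates nor any description of the steady state.
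\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ} on $[0,1]$, with $\sigma,\gamma>0$ and a space-time white noise $\xi$, is
\begin{equation}\label{eq:KPZ}
\partial_t\mathbf h=\sigma\partial_X^2\mathbf h-\gamma(\partial_X\mathbf h)^2+\sqrt{2\sigma}\,\xi .
\end{equation}
Set $\lambda=\gamma/\sigma$ and $\beta=\lambda\sqrt{2\sigma}$. The Cole-Hopf solution is $\mathbf h=-\lambda^{-1}\log\bZ$, where $\bZ$ solves the stochastic heat equation (SHE)
\begin{equation}\label{eq:SHE}
\partial_t\bZ=\sigma\partial_X^2\bZ+\beta\bZ\xi .
\end{equation}
The sign of $\xi$ is immaterial. The open KPZ equation usually means \eqref{eq:SHE} with Robin boundary conditions. This paper concerns the Dirichlet conditions $\bZ_t(0)=\bZ_t(1)=0$.

Bertini and Giacomin \cite{BG} derived \eqref{eq:KPZ} on the line from the asymmetric simple exclusion process (ASEP), using the discrete Cole-Hopf transform of G\"artner \cite{G}. Non-simple jumps were treated in \cite{DT,YLR}, and at stationarity in \cite{GJ}. With reservoirs, Corwin and Shen \cite{CS} and Parekh \cite{P} obtained Robin boundary conditions from open ASEP; see also \cite{GPS}. Yang \cite{Y} extended this to non-simple jumps, and that paper is our starting point. Later, \cite{YB} allowed general lower-order perturbations of the reservoirs for nearest-neighbor jumps.

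Suppose that particles drift to the right, between reservoirs of densities $\rho_-$ and $\rho_+$. If $\rho_->1/2>\rho_+$, the current saturates and the bulk density settles at $1/2$, whatever the values of $\rho_\pm$. This is the \emph{maximal current phase} \cite{Kr,DEHP,PS}. In it the system selects by itself the density at which KPZ fluctuations are visible. The results above do not reach this phase, and they have the following restrictions.
\begin{itemize}
\item On an interval of length $N$, both reservoir densities must be $1/2+O(N^{-1/2})$. This is a shrinking window around the triple point, a single corner of the phase. In \cite{CS,P,Y} the rates must also obey a Liggett-type relation.
\item For non-simple jumps, \cite{Y} requires the asymmetries of the different jump lengths to lie within $N^{-1/2+\beta_{\mathrm c}}$ of prescribed values, for a small $\beta_{\mathrm c}$. It also requires near-stationary initial data.
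\item Steady-state limits are known for nearest-neighbor models near the triple point \cite{CK,YB,SY}. Those proofs use the matrix product ansatz or a comparison with it.
\end{itemize}
The closest result inside the maximal current phase is by Barraquand, Blondel and Simon \cite{BBS}. They derive the Dirichlet SHE, including the initial datum $-\delta_0'$, from half-line ASEP with one particular reservoir. Their proof uses the exact G\"artner transform and moment formulas from duality. The Dirichlet SHE also arises from half-space polymers \cite{P2}.

We show that the Dirichlet SHE is the limit for all finite-range jump rates and all local reservoirs in the maximal current phase. To our knowledge, this is the first derivation of a KPZ equation with boundary for an open set of non-integrable particle systems. The difficulty is that each reservoir holds a layer of about $\sqrt N$ sites far from equilibrium. The entropy production bound on which \cite{Y} rests uses nearly reversible reservoirs, and energy solutions \cite{GJ,GPS} use a product invariant measure. Neither is available. We use three other ingredients.
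\begin{itemize}
\item In the bulk, we multiply the transform of \cite{DT} by a corrector that removes all diverging errors \emph{for every configuration}. This is a perturbed test function argument in the spirit of \cite{PSV}. The corrector is summable because a certain three-particle hitting time has finite mean.
\item At the boundary, a Dirichlet condition needs only an inequality. We turn a statement about invariant measures on the half-line into a pointwise inequality, by the duality with coboundaries familiar from ergodic optimization.
\item The first two steps show that the current is maximal. This forces local equilibrium at density $1/2$, and it replaces the two-blocks estimate.
\end{itemize}

\subsection{Definitions}
Throughout, $N$ is large, $\e=N^{-1/2}$ and $\theta=\lambda\e$. Notation is collected in Appendix \ref{sec:notation}.
\begin{itemize}
\item Fix $m\geq1$, rates $\alpha_1>0$ and $\alpha_2,\dots,\alpha_m\geq0$, and real numbers $\gamma_1,\dots,\gamma_m$ with $\gamma_k=0$ whenever $\alpha_k=0$. Define
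\[
\sigma=\sum_kk^2\alpha_k,\qquad\gamma=\sum_kk\gamma_k .
\]
We assume $\gamma>0$. The case $\gamma<0$ is its mirror image.
\item Configurations are $\eta\in\{\pm1\}^{\{1,\dots,N\}}$, where $+1$ is a particle. For $y<z\leq y+m$, the spins at $y$ and $z$ are exchanged at rate
\[
c_{yz}(\eta)=\alpha_{z-y}+\tfrac12\e\gamma_{z-y}(\eta_y-\eta_z).
\]
Thus particles jump by $\pm k$ at rate $\alpha_k\pm\e\gamma_k$, subject to exclusion.
\item The window $(\eta_1,\dots,\eta_m)$ jumps from $\zeta$ to $\zeta'$ at rate $c^N_-(\zeta,\zeta')$. The window $(\eta_N,\dots,\eta_{N-m+1})$ does so at rate $c^N_+(\zeta,\zeta')$. We only assume that these nonnegative rates have finite limits $c_\pm$ as $N\to\infty$.
\item Let $L$ be the generator of these transitions. The process $\eta_t$ has generator $N^2L$.
\end{itemize}

\begin{definition}
The \emph{height function} $H_{t,x}$, $0\leq x\leq N$, satisfies $H_{t,x-1}-H_{t,x}=\eta_{t,x}$. An exchange of $y<z$ adds $\eta_y-\eta_z$ to $H_x$ for $y\leq x<z$. Reservoir moves do not change $H_x$ for $m\leq x\leq N-m$. The \emph{microscopic Cole-Hopf transform} is
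\[
Z_{t,x}=\exp(-\theta H_{t,x}+\nu_Nt),\qquad\nu_N=\lambda\gamma N+\nu_0,
\]
where the constant $\nu_0$ comes from Proposition \ref{prop:bulk}. We write $Z^N_t\in C[0,1]$ for the linear interpolation of $x/N\mapsto Z_{t,x}$.
\end{definition}

\begin{definition}\label{def:density}
Let $L^0_\pm$ be the generator on $\{\pm1\}^{\{1,2,\dots\}}$ with exchange rates $\alpha_k$ and with reservoir $c_\pm$ acting on the first $m$ sites. The \emph{density} of an invariant measure $\pi$ of $L^0_\pm$ is $\rho(\pi)=\lim_KK^{-1}\sum_{x\leq K}\pi(\eta_x=1)$. This limit exists by Lemma \ref{lem:boundary}.
\end{definition}

\begin{definition}\label{def:SHE}
Let $\psi(X)=\sin\pi X$, and let $\mathbf P_t$ be the Dirichlet heat kernel of $\sigma\partial_X^2$ on $[0,1]$. The kernel $\mathbf Q_t(X,Y)=\mathbf P_t(X,Y)/(\psi(X)\psi(Y))$ extends continuously to $[0,1]^2$. For a finite measure $\mu$ on $[0,1]$, let $\bZ^\mu$ be the adapted solution of
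\begin{equation}\label{eq:mild}
\bZ_t(X)=\psi(X)\int\mathbf Q_t(X,Y)\,\mu(\dd Y)+\beta\int_0^t\!\!\int_0^1\mathbf P_{t-s}(X,Y)\bZ_s(Y)\,\xi(\dd s,\dd Y)
\end{equation}
with $\sup_{t\leq T}t^{3/4}\E\|\psi\bZ_t\|_2^2<\infty$ for all $T$.
\end{definition}
Thus $\mu$ stands for $\psi\bZ_0\,\dd X$, and atoms at $0$ and $1$ represent derivatives of delta functions. Appendix \ref{sec:SHE} shows that $\bZ^\mu$ exists, is unique, and is positive on $(0,\infty)\times(0,1)$ if $\mu\neq0$.

\subsection{Main Results}

\begin{ass}[Maximal current phase]\label{ass}
Every invariant measure of $L^0_-$ has density greater than $1/2$. Every invariant measure of $L^0_+$ has density less than $1/2$.
\end{ass}

\begin{remark}
By Lemma \ref{lem:boundary}, Assumption \ref{ass} is certified by finitely many strict inequalities, so it is an open condition on the rates. We need neither irreducibility of the reservoirs nor uniqueness of the invariant measures. For work on such reservoirs with a symmetric bulk, see \cite{ELX,E}.

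The reservoirs of \cite{Y} flip site $j\leq m$ to $\pm1$ at a constant rate $\beta_j^\pm$. For them, $x\mapsto\pi(\eta_x)$ solves a closed linear equation. It equals the mean of $(\beta_j^+-\beta_j^-)/(\beta_j^++\beta_j^-)$ at the site $j$ where a symmetric walk from $x$, killed at rate $\beta_j^++\beta_j^-$, dies. So there is a single density, and Assumption \ref{ass} holds if, for example, $\beta_j^+>\beta_j^-$ on the left and $\beta_j^+<\beta_j^-$ on the right.
\end{remark}

We choose the free additive constant in $H$ so that
\[
\mu^N=\frac1N\sum_{x=0}^N\big(\psi(x/N)+\e\big)Z_{0,x}\,\delta_{x/N}
\]
is a probability measure. For \emph{any} sequence of initial configurations, $\mu^N$ converges weakly along a subsequence.

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass} holds and that $\mu^N\to\mu$ weakly on $[0,1]$.
\begin{enumerate}
\item The processes $Z^N$ are tight in $D([\delta,T],C[0,1])$ for all $0<\delta<T$. Every limit point equals $\bZ^{\tilde\mu}$ for a random measure $\tilde\mu$ independent of $\xi$. We have $\tilde\mu=\mu$ on $(0,1)$ and $C^{-1}\mu\leq\tilde\mu\leq C\mu$, where $C$ depends only on the rates.
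\item If $\mu(\{0,1\})=0$, then $Z^N\to\bZ^\mu$ in law. Hence $\e H_{t,NX}-\lambda^{-1}\nu_Nt$ converges in law, locally uniformly on $(0,\infty)\times(0,1)$, to the solution $-\lambda^{-1}\log\bZ^\mu$ of \eqref{eq:KPZ}.
\item If $\mu$ is $\delta_0$ or $\delta_1$, then $Z^N/Z^N_1(1/2)\to\bZ^\mu/\bZ^\mu_1(1/2)$ in law.
\end{enumerate}
\end{theorem}

Part (2) covers every continuous initial height profile, and also the narrow wedge, which \cite{Y} left for future work. Part (3) covers the empty and the full lattice.

For the second result, define the normalized profiles
\[
X^N_t=Z^N_t\Big/\frac1N\sum_x\big(\psi(x/N)+\e\big)Z_{t,x},\qquad\bX^\mu_t=\bZ^\mu_t\Big/\int_0^1\psi\bZ^\mu_t .
\]
The first is a function of $\eta_t$ alone. The second is a Markov process.

\begin{theorem}\label{thm:stat}
The process $\bX$ has a unique invariant law $\Pi$, which depends only on $\sigma$ and $\gamma$. Under $\Pi$, the function $\bX/\psi$ is almost surely continuous and positive on $[0,1]$. If Assumption \ref{ass} holds, then for every bounded Lipschitz $F:C[0,1]\to\R$,
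\begin{equation}\label{eq:forget}
\lim_{t\to\infty}\ \limsup_{N\to\infty}\ \sup_{\eta_0}\big|\E F(X^N_t)-\Pi(F)\big|=0 .
\end{equation}
In particular, $X^N\to\Pi$ in law under any sequence of stationary measures $\pi^N$. Started from $\pi^N$, the process $Z^N$ converges to the solution of the Dirichlet SHE with initial law $\Pi$.
\end{theorem}

So the steady-state partial sums $\e\sum_{NX<x\leq NX'}\eta_x$ converge to $\lambda^{-1}\log(\bX(X')/\bX(X))$. This limit diverges logarithmically at the boundary, with a coefficient that does not depend on the reservoirs. Open ASEP belongs to our class, so every model in the class has the same limiting steady state as open ASEP with the same $\sigma$ and $\gamma$. For the stationary laws with Robin conditions, see \cite{CK,BLD,SY}.

The last statement shows that Assumption \ref{ass} does describe the maximal current phase. Let $J_N=\pi^N(LH_x)/(\e\gamma)$ be the normalized stationary current. It does not depend on $x$.

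\begin{prop}\label{prop:sharp}
Under Assumption \ref{ass} we have $J_N\to1$. If instead every invariant measure of $L^0_-$ has density at most $\rho<1/2$, then $\limsup_NJ_N\leq4\rho(1-\rho)<1$. The mirror statement holds for $L^0_+$.
\end{prop}

We do not treat the critical case of density exactly $1/2$, which includes the setting of \cite{Y}. We also leave out reservoirs with invariant measures on both sides of $1/2$, if there are any of interest. We do not give a formula for $\Pi$.

Section \ref{sec:mSHE} derives the microscopic SHE. Section \ref{sec:HK} contains heat kernel estimates, and Section \ref{sec:reg} deduces moment bounds and tightness. Section \ref{sec:LE} proves local equilibrium. Sections \ref{sec:proof} and \ref{sec:stat} prove the main results. The appendices treat two Poisson equations and the limiting SPDE.

\section{Microscopic Stochastic Heat Equation}\label{sec:mSHE}

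We extend configurations to $\Z$ by freezing the spins outside $\{1,\dots,N\}$ at $+1$, and we extend $H$ and $Z$ accordingly. Since $Z_x/Z_{x-1}=e^{\theta\eta_x}$, the function $Z$ varies by a bounded factor over $\e^{-1}$ sites. Hence, for every configuration,
\begin{equation}\label{eq:harnack}
\max_{0\leq x\leq N}Z_x\lesssim\e^{-1}\langle Z,1\rangle,\qquad\max_{0\leq x\leq N}Z_x\lesssim\e^{-1/2}\|Z\|_2 .
\end{equation}

\subsection{Bulk Expansion}
In this subsection we work on $\Z$, without reservoirs. Write $\eta_A=\prod_{x\in A}\eta_x$. Let $\cA$ be the Banach algebra of functions $u=\sum_Au_A\eta_A$ with $\|u\|=\sum_A|u_A|<\infty$. We call $u$ \emph{localized} if $\sum_A|u_A|\exp(c\max_{x\in A}|x|)<\infty$ for some $c>0$. Let $\tau$ be the shift, $\tau\eta_x=\eta_{x+1}$. Define
\[
\sT u=e^{\theta\eta_1}\tau u,\qquad\cL u=\sum_{y<z}c_{yz}\Big(e^{-\theta(\eta_y-\eta_z)\mathbf 1_{y\leq0<z}}\,u(\eta^{yz})-u(\eta)\Big),
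\]
where $\eta^{yz}$ is the exchanged configuration. The purpose of these operators is that
\[
Z_x\tau^x\sT u=Z_{x+1}\tau^{x+1}u,\qquad L(Z_x\tau^xu)=Z_x\tau^x\cL u .
\]
Set $\omega_j=\sum_k\alpha_k(k-|j|)_+$. Then $\sum_j\omega_j=\sigma$, and
\begin{equation}\label{eq:fejer}
\mathsf D:=\sum_k\alpha_k(\sT^k+\sT^{-k}-2)=(\sT+\sT^{-1}-2)\sum_j\omega_j\sT^j .
\end{equation}

\begin{prop}\label{prop:bulk}
There are $\nu_0\in\R$, a localized $g_2$ that is homogeneous of degree $2$, and $g_3\in\cA$ that is homogeneous of degree $3$, all independent of $N$, with the following property. For $g=1+\e^2g_2+\e^3g_3$,
\begin{equation}\label{eq:bulk}
(\cL+\e^2\lambda\gamma+\e^4\nu_0)\,g=\mathsf D1+\e^2(\sT-1)r_1+\e^4r_0,
\end{equation}
where $r_0$ and $r_1$ converge in $\cA$ as $\e\to0$, to limits with no constant term.
\end{prop}

\begin{proof}
All expansions are in $\cA$. Every $O(\e^4)$ term below converges after division by $\e^4$.

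\emph{Step 1: the uncorrected transform.} With $k=z-y$, we have
\[
\cL1=\sum_{y\leq0<z}\big(-a_k(\eta_y-\eta_z)+b_k(1-\eta_y\eta_z)\big),
\]
where
\[
2a_k=\alpha_k\sinh2\theta-\e\gamma_k(\cosh2\theta-1),\qquad2b_k=\alpha_k(\cosh2\theta-1)-\e\gamma_k\sinh2\theta .
\]
Here $a_k=\alpha_k\theta+O(\e^3)$ is odd in $\e$, and $b_k=\e^2\lambda(\lambda\alpha_k-\gamma_k)+O(\e^4)$ is even. Also $\sT^k1=e^{\theta(\eta_1+\dots+\eta_k)}$ and $\sT^{-k}1=e^{-\theta(\eta_0+\dots+\eta_{1-k})}$.

The terms of order $\e$ in $\cL1$ and $\mathsf D1$ agree. At order $\e^2$, the constant term of $\cL1-\mathsf D1$ is $-\lambda\gamma$, and the coefficients of its quadratic terms add up to
\[
-\lambda\sum_kk(\lambda\alpha_k-\gamma_k)-\lambda^2\sum_kk(k-1)\alpha_k=\lambda\gamma-\lambda^2\sigma=0 .
\]
Therefore $(\cL+\e^2\lambda\gamma)1-\mathsf D1=\e^2q_2+\e^3q_3+O(\e^4)$. Here $q_2$ is a local homogeneous quadratic whose coefficients sum to zero, and $q_3$ is local, odd, and of degree at most $3$.

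\emph{Step 2: reduction modulo translations.} Let $S$ be the generator of symmetric exclusion with rates $\alpha_k$. On polynomials of degree at most $3$, we have $\cL=S+\e S'+O(\e^2)$, where
\[
S'u=\sum_{y<z}(\eta_y-\eta_z)\Big(\tfrac12\gamma_{z-y}\big(u(\eta^{yz})-u\big)-\lambda\alpha_{z-y}\mathbf 1_{y\leq0<z}\,u(\eta^{yz})\Big).
\]
These operators are bounded, because each monomial is affected by boundedly many exchanges.

Let $u$ be homogeneous of degree $n\geq1$. Let $\bar u$ be the function on translation classes of $n$-point sets obtained by summing $u_A$ over each class. Then $\overline{Su}=\bar S\bar u$, where $\bar S$ generates $n$ symmetric exclusion particles modulo translation. Suppose that $\bar u=0$ and $\sum_A|u_A||\min A|<\infty$. Telescoping each $\eta_A-\eta_{A-\min A}$ gives $u=(\tau-1)v$ with $v\in\cA$ homogeneous of degree $n$. If $u$ is localized, so is $v$.

\emph{Step 3: order $\e^2$.} By Lemma \ref{lem:two} and Step 2, there are localized quadratics $g_2$ and $v_2$ with $q_2+Sg_2=(\tau-1)v_2$.

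Let $\Theta$ be the involution induced by $\eta_x\mapsto-\eta_{1-x}$. It commutes with $\cL$ and $S$, and $\Theta\sT=\sT^{-1}\Theta$. So $q_2$ is $\Theta$-invariant, and after averaging we may assume that $g_2$ is too. Since $(\tau-1)v_2=(\sT-1)v_2-\theta\eta_1\tau v_2+O(\e^2)$, we get
\begin{equation}\label{eq:step3}
(\cL+\e^2\lambda\gamma)(1+\e^2g_2)-\mathsf D1=\e^2(\sT-1)v_2+\e^3q+O(\e^4).
\end{equation}
The function $q=q_3+S'g_2-\lambda\eta_1\tau v_2$ is localized, odd, and of degree at most $3$.

The left side of \eqref{eq:step3} is $\Theta$-invariant, so we may average the identity with its image. This replaces $v_2$ by $(v_2-\sT^{-1}\Theta v_2)/2$, which is a homogeneous quadratic up to $O(\e)$. It also makes $q$ invariant, which means that $q_{1-A}=-q_A$.

\emph{Step 4: order $\e^3$.} The linear part of $q$ now has coefficient sum zero. For its cubic part $q'$, the function $\bar q'$ of the two gaps is antisymmetric and decays exponentially. Lemma \ref{lem:three} gives a summable $\bar g_3$ with $\bar S\bar g_3=-\bar q'$. Lift it to $g_3\in\cA$ by using the representatives with $\min A=0$.

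The sets that appear in $Sg_3$ have $|\min A|\leq m$. So Step 2 gives $q+Sg_3=(\tau-1)v_3$ with $v_3\in\cA$. Finally,
\[
\e^3(\tau-1)v_3=\e^2(\sT-1)(\e v_3)+O(\e^4).
\]
This proves \eqref{eq:bulk}, with $\nu_0$ chosen to cancel the constant term in the limit of $r_0$.
\end{proof}

\subsection{Boundary Expansion}
Let $\Delta^0$ be the lattice Laplacian with Neumann conditions. Thus $\Delta^0f_x$ is the sum of $f_y-f_x$ over the neighbors $y\in\{0,\dots,N\}$ of $x$. Set $\bar H_x=\sum_j\omega_jH_{x+j}$.

At the left boundary, the drift $L^0_-H_x$ is a local function of $\eta$. For $x\geq m$ it equals $\Delta^0\bar H_x$, by the identity behind \eqref{eq:fejer}. So the local function
\begin{equation}\label{eq:w}
w_-=\sum_{x=0}^K\big(L^0_-H_x-\Delta^0\bar H_x\big)=\sum_{x=0}^KL^0_-H_x+\sum_j\omega_j\eta_{K+1+j}
\end{equation}
does not depend on $K\geq m$. Define $w_+$ in the same way at the right boundary. The two ends are exchanged by $\eta_x\mapsto-\eta_{N+1-x}$ and $H_x\mapsto H_{N-x}$.

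\begin{lemma}\label{lem:boundary}
If $\pi$ is invariant for $L^0_\mp$, then $\rho(\pi)$ exists and $\pi(w_\mp)=\pm\sigma(2\rho(\pi)-1)$. If $\pi(w_-)>a$ for all invariant $\pi$, then there is a local function $g_-$ with $w_-+L^0_-g_->a$ everywhere, and conversely. The same holds with the inequalities reversed, and at the right boundary.
\end{lemma}

\begin{proof}
Since $H_{x-1}-H_x$ is a local function, $\pi(L^0_-H_x)$ does not depend on $x$. It must vanish, because \eqref{eq:w} is bounded in $K$. So $\pi(w_-)=\sum_j\omega_j\pi(\eta_{K+1+j})$ for all $K\geq m$. Averaging over $K$ proves the first claim.

The generator $L^0_-$ defines a Feller semigroup $P^0_t$ on a compact space, and local functions form a core \cite[Theorem I.3.9]{L}. Suppose that $\pi(w_-)>a$ for all invariant $\pi$. Then $T^{-1}\int_0^TP^0_tw_-\,\dd t>a$ everywhere for some $T$. Otherwise a weak limit of time-averaged laws would be an invariant measure with $\pi(w_-)\leq a$.

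The function $f=\int_0^T(1-t/T)P^0_tw_-\,\dd t$ satisfies $w_-+L^0_-f=T^{-1}\int_0^TP^0_tw_-\,\dd t$. Approximating $f$ in the graph norm by a local function gives $g_-$. The converse follows by integrating against $\pi$.
\end{proof}

\subsection{Matching Expressions}
Fix local functions $g_\pm$ at the two ends, and fix $\kappa\geq0$. Define the corrected transform and a Robin Laplacian by
\[
Y_x=Z_x\big(\tau^xg-\theta\mathbf 1_{x=0}\,g_--\theta\mathbf 1_{x=N}\,g_+\big),\qquad\Delta\varphi_x=N^2\big(\Delta^0\varphi_x-\kappa\e\mathbf 1_{x\in\{0,N\}}\varphi_x\big).
\]
Note that $Y_x=(1+O(\e))Z_x$.

\begin{prop}\label{prop:mSHE}
For every $\varphi:\{0,\dots,N\}\to\R$, we have
\begin{equation}\label{eq:mSHE}
\dd\langle Y_t,\varphi\rangle=\Big(\sigma\langle Y_t,\Delta\varphi\rangle+\mathscr E_t(\varphi)-\e^{-1}\big(W_{t,0}\varphi_0+W_{t,N}\varphi_N\big)\Big)\dd t+\dd M_t(\varphi),
\end{equation}
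where
\[
\mathscr E(\varphi)=\langle Z\tau^xr_0,\varphi\rangle-\langle Z\tau^xr_1,\nabla\varphi\rangle+\e\langle F,\Delta\varphi\rangle+\e\sum_x\big(B_x\varphi_x+B'_x\nabla\varphi_x\big).
\]
The coefficients do not depend on $\varphi$, and they have the following properties.
\begin{itemize}
\item We have $|F_x|\lesssim Z_x$ and $|B_x|+|B'_x|\leq e_xZ_x$, where $e$ is deterministic and $\sum_xe_x\lesssim1$.
\item Uniformly in the configuration, $W_0=\big(\lambda(w_-+L^0_-g_-)-\sigma\kappa+o(1)\big)Z_0$, and likewise for $W_N$.
\item There is a fixed $\mathfrak k\in\ell^1(\Z)$ such that a transition located at $y$ changes $Y_x$ by at most $\e\,\mathfrak k(x-y)Z_x$. The martingale $M(\varphi)$ satisfies $\dd\langle M(\varphi)\rangle_t\lesssim\langle Z_t^2,\varphi^2\rangle\,\dd t$.
\item If $\varphi$ samples a fixed smooth function, then, with $\mathfrak v=\lambda^2\sum_kk^2\alpha_k(\eta_0-\eta_k)^2$,
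\begin{equation}\label{eq:bracket}
\dd\langle M(\varphi)\rangle_t=\big(\langle Z_t^2\tau^x\mathfrak v,\varphi^2\rangle+O(\e\|Z_t\|_2^2)\big)\dd t .
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
Put $\bar Z_x=\sum_j\omega_jZ_{x+j}$. Then $\bar Z=\sigma Y+\e F$ with $|F|\lesssim Z$. Put $Q_x=\e^2Z_x\tau^xr_1$ for $1\leq x\leq N$, and $Q_0=Q_{N+1}=0$. Define $R_x$ by
\begin{equation}\label{eq:R}
(N^{-2}\partial_t+L)Y_x=\Delta^0\bar Z_x+Q_{x+1}-Q_x+\e^4Z_x\tau^xr_0+R_x .
\end{equation}

Suppose first that $m\leq x\leq N-m$. By \eqref{eq:bulk} and \eqref{eq:fejer}, $R_x$ comes only from reservoir moves and from the missing exchanges across the two ends. These do not change $Z_x$. They change only those monomials of $\tau^xg$ that come within distance $m$ of an end. Each monomial of $g_3$ does so for boundedly many $x$, and $g_2$ is localized. Hence
\[
|R_x|\lesssim\big(\e^2e^{-c(x\wedge(N-x))}+\e^3e'_x\big)Z_x,\qquad\sum_xe'_x\lesssim1 .
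\]
For $x<m$, expanding to first order in $\e$ gives
\[
R_x=-\theta Z_0\big(L^0_-H_x-\Delta^0\bar H_x+\mathbf 1_{x=0}L^0_-g_-+o(1)\big).
\]
The same expansion holds at the right end.

Multiply \eqref{eq:R} by $N\varphi_x$, sum over $x$, and sum by parts. The first term gives
\[
\langle\bar Z,\Delta\varphi\rangle+\kappa\e^{-1}(\bar Z_0\varphi_0+\bar Z_N\varphi_N).
\]
The $Q$ and $r_0$ terms give the first two terms of $\mathscr E$. The part $\e^3e'_x$ of $R_x$ gives $B$. In the rest of $R_x$, on the left half of the interval, substitute $\varphi_x=\varphi_0+N^{-1}\sum_{1\leq y\leq x}\nabla\varphi_y$. By \eqref{eq:w}, the coefficient of $\varphi_0$ is
\[
-\e^{-1}\big(\lambda(w_-+L^0_-g_-)+o(1)\big)Z_0 .
\]
The gradients give $B'$. Here we use that $e^{-cx}$ beats the growth $Z_x/Z_0\leq e^{\theta x}$. The right half is the same. This proves \eqref{eq:mSHE}.

A transition at $y$ changes $Z_x$ only when $|x-y|\leq m$, and then by $O(\e)Z_x$. It changes $\tau^xg$ only through the monomials that come within distance $m$ of $y$. This gives $\mathfrak k$, since $g_2,g_3\in\cA$. The transitions at $y$ have total rate $O(N^2)$. By Young's inequality, the bracket density is at most a constant times
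\[
N^2\sum_y\Big(N^{-1}\e\sum_x\mathfrak k(x-y)Z_x|\varphi_x|\Big)^2\lesssim\langle Z^2,\varphi^2\rangle .
\]
For smooth $\varphi$, an exchange of $y$ and $y+k$ in the bulk changes $\langle Y,\varphi\rangle$ by $-N^{-1}\theta k(\eta_y-\eta_{y+k})Z_y\varphi_y$. The remaining change obeys the previous bound with an extra factor $\e$. Transitions near the ends contribute $O(N^{-1}\max Z^2)$ to the bracket density. Now \eqref{eq:bracket} follows from \eqref{eq:harnack}.
\end{proof}

Except in the second half of the proof of Proposition \ref{prop:sharp}, we suppose from now on that Assumption \ref{ass} holds. By Lemma \ref{lem:boundary}, we can then fix $g_\pm$ and $\kappa>0$ so that
\begin{equation}\label{eq:sign}
0\leq W_{t,x}\lesssim Z_{t,x}\qquad\text{for }x\in\{0,N\}.
\end{equation}
This is the only use of the assumption.

\section{Heat Kernel Estimates}\label{sec:HK}

Let $P_t=e^{\sigma t\Delta}$, and write $P_tf(x)=\langle p_t(x,\cdot),f\rangle$. The kernel $p_t$ is symmetric. It is the density of a reflected random walk that is killed at the endpoints. Define
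\[
d_x=2\kappa^{-1}\e+N^{-1}\big(x\wedge(N-x)\big),\qquad\tilde t=t+N^{-2}.
\]
The weight $d_x$ is comparable to $\psi(x/N)+\e$.

\begin{lemma}\label{lem:HK}
Let $t\leq T$ and $\varphi=p_t(x,\cdot)$. Then
\begin{gather}
\|\varphi\|_2\lesssim\tilde t^{-1/4}\wedge d_x\tilde t^{-3/4},\qquad\|\varphi-p_t(x',\cdot)\|_2\lesssim N^{-1}|x-x'|\,\tilde t^{-3/4},\label{eq:HK1}\\
\|\varphi\|_\infty\lesssim\tilde t^{-1/2}\wedge d_x\tilde t^{-1},\qquad\|\nabla\varphi\|_\infty+\e^{-1}(\varphi_0+\varphi_N)\lesssim\tilde t^{-1},\label{eq:HK2}\\
\|\Delta\varphi\|_1\lesssim N^{1/20}\tilde t^{-1},\qquad\|d\varphi\|_2\lesssim d_x\,t^{-1/4}.\label{eq:HK3}
\end{gather}
Moreover, $\|\nabla P_tf\|_2\lesssim\tilde t^{-1/2}\|f\|_2$ and $\|\Delta P_tf\|_2\lesssim\tilde t^{-1}\|f\|_2$ for all $f$.
\end{lemma}

\begin{proof}
Write $\|f\|_{(j)}=\|(-\Delta)^{j/2}f\|_2$. Then
\[
\|f\|_{(1)}^2=\|\nabla f\|_2^2+\kappa\e^{-1}(f_0^2+f_N^2)\gtrsim\|f\|_2^2 .
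\]
Since $\|\Delta\|\lesssim N^2$, the spectral theorem gives $\|P_tf\|_{(j)}\lesssim\tilde t^{-j/2}\|f\|_2$. This proves the last sentence of the lemma.

Extend $\nabla f$ to a function $Df$ on $\{0,\dots,N+1\}$ by $Df_0=\kappa\e^{-1}f_0$ and $Df_{N+1}=-\kappa\e^{-1}f_N$. Then
\[
N(Df_{x+1}-Df_x)=\Delta f_x,\qquad\|Df\|_2\lesssim\|f\|_{(1)},\qquad|f_x|\lesssim d_x\|Df\|_\infty .
\]
Apply the elementary inequality $\|f\|_\infty^2\lesssim\|f\|_2^2+\|f\|_2\|\nabla f\|_2$ to $P_tf$ and to $DP_tf$. We get
\[
\|P_tf\|_\infty\lesssim\tilde t^{-1/4}\|f\|_2,\qquad\|DP_tf\|_\infty\lesssim\tilde t^{-3/4}\|f\|_2 .
\]
Duality gives \eqref{eq:HK1}. Taking $f=p_{t/2}(x,\cdot)$ then gives \eqref{eq:HK2}, as well as $\|\Delta\varphi\|_2\lesssim\tilde t^{-5/4}$.

By Bernstein's inequality, the mass of $\varphi$ at macroscopic distance more than $N^{1/10}\tilde t^{1/2}$ from $x$ is smaller than any power of $N$. Applying Cauchy-Schwarz within this distance gives the first bound in \eqref{eq:HK3}.

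For the second, a direct computation shows that $\Delta d\leq0$ and $\Delta(d^2)\leq2$, including at the endpoints. Since $1\leq s^{-1/2}d+\mathbf 1_{d\leq\sqrt s}$, the inequality $P_sd\leq d$ and \eqref{eq:HK2} give $P_s1(x)\lesssim d_xs^{-1/2}$. Therefore
\[
P_t(d^2)(x)\leq d_x^2+2\sigma\int_0^tP_s1(x)\,\dd s\lesssim d_x^2+d_x\sqrt t .
\]
Finally, $\|d\varphi\|_2^2\leq\|\varphi\|_\infty P_t(d^2)(x)\lesssim d_x^2t^{-1/2}$ by \eqref{eq:HK2}.
\end{proof}

\section{Stochastic Regularity Estimates}\label{sec:reg}

Testing \eqref{eq:mSHE} against $\varphi^s=p_{t-s}(x,\cdot)$ gives the Duhamel formula
\begin{equation}\label{eq:duhamel}
Y_{t,x}=P_tY_0(x)+\int_0^t\mathscr E_s(\varphi^s)\,\dd s+\int_0^t\dd M_s(\varphi^s)-\e^{-1}\int_0^t\big(W_{s,0}\varphi^s_0+W_{s,N}\varphi^s_N\big)\dd s .
\end{equation}
By \eqref{eq:sign}, we may drop the last term in upper bounds. For fixed $N$, all moments below are finite, because the number of jumps is dominated by a Poisson variable. We write $\hat t=t+N^{-1}$.

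\subsection{Arbitrary Initial Data}

\begin{lemma}\label{lem:initial}
There is $T_0>0$ such that, whenever $\langle Z_0,d\rangle\lesssim1$, we have for all $t\leq T_0$
\[
\E\|Z_t\|_2^2\lesssim t^{-3/2},\qquad\E\|dZ_t\|_2^2\lesssim t^{-3/4}.
\]
\end{lemma}

\begin{proof}
Let $a(t)^2=\E\|dZ_t\|_2^2$ and $b(t)^2=\E\|Z_t\|_2^2$. Put $K_a=\sup_{t\leq T_0}t^{3/8}a(t)$ and $K_b=\sup_{t\leq T_0}\hat t^{3/4}b(t)$. We take $L^2$ norms in $x$ of the first three terms of \eqref{eq:duhamel}.
\begin{itemize}
\item By \eqref{eq:HK1} and \eqref{eq:HK3}, we have $\|P_tY_0\|_2\lesssim t^{-3/4}$ and $\|dP_tY_0\|_2\lesssim t^{-1/4}$. Also $\|P_tY_0\|_2\leq\|Y_0\|_2\lesssim N^{3/4}$, by \eqref{eq:harnack} and $d\gtrsim\e$.
\item Let $u=t-s$. By Lemma \ref{lem:HK} and \eqref{eq:harnack}, the $L^2$ norm of $x\mapsto\mathscr E_s(p_u(x,\cdot))$ is at most a constant times
\[
\big(u^{-1/2}+\e\tilde u^{-1}+\e^{1/2}u^{-3/4}\big)\|Z_s\|_2\lesssim\big(u^{-1/2}+N^{-1/4}u^{-7/8}\big)\|Z_s\|_2 .
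\]
We integrate this against $b(s)\leq K_b\hat s^{-3/4}$. The result is $O(T_0^{1/8}K_b\hat t^{-3/4})$. It is also $O(K_bt^{-3/8})$, because $\hat s^{-3/4}\leq N^{1/4}s^{-1/2}$.
\item By the bracket bound and \eqref{eq:HK1}, the mean square of the martingale term is at most a constant times
\[
\int_0^t\min\big((t-s)^{-3/2}a(s)^2,\ (t-s)^{-1/2}b(s)^2\big)\dd s\lesssim T_0^{1/4}(K_a+K_b)^2\,\hat t^{-3/2}.
\]
For $t\geq N^{-1}$ we used the first entry on $[0,t/2]$ and the second on $[t/2,t]$. For $t<N^{-1}$ we used the second throughout. With the weight $d$, \eqref{eq:HK3} gives instead $\int_0^t(t-s)^{-1/2}a(s)^2\,\dd s\lesssim T_0^{1/2}K_a^2t^{-3/4}$.
\end{itemize}
Thus $K_b\lesssim1+T_0^{1/8}(K_a+K_b)$ and $K_a\lesssim1+K_b+T_0^{1/4}K_a$. For small $T_0$, both are bounded.
\end{proof}

\subsection{Regularity at Positive Times}

\begin{lemma}\label{lem:holder}
Suppose that $\|Z_0\|_2\leq1$. For $p\geq4$ and $t,t'\in[\delta,T]$, we have
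\[
\|Z_{t,x}\|_{L^p(\Omega)}\lesssim d_x^{1/4},\qquad\|Z_{t,x}-Z_{t',x'}\|_{L^p(\Omega)}\lesssim\big(|t-t'|+N^{-1}|x-x'|+N^{-1}\big)^{1/9}.
\]
\end{lemma}

\begin{proof}
Let $z(s)=\max_y\|Z_{s,y}\|_{L^p(\Omega)}$ and $u=t-s$. Let $\varphi^s$ be either $p_u(x,\cdot)$ or a difference of two such kernels. By Lemma \ref{lem:HK} and Minkowski's inequality,
\begin{equation}\label{eq:Ep}
\|\mathscr E_s(\varphi^s)\|_{L^p(\Omega)}\lesssim\big(\|\varphi^s\|_2+\|\nabla\varphi^s\|_2+N^{-1/4}u^{-15/16}\big)z(s).
\end{equation}
The last term bounds $\e N^{1/20}\tilde u^{-1}$, which accounts for $F$, $B$ and $B'$.

For the martingale we use the Burkholder-Rosenthal inequality $\E|M|^p\lesssim\E\langle M\rangle^{p/2}+\E\sum|\text{jumps}|^p$. The jump bound of Proposition \ref{prop:mSHE} and $\|\varphi^s\|_\infty\lesssim N$ give
\begin{equation}\label{eq:Mp}
\E\Big|\int_0^t\dd M_s(\varphi^s)\Big|^p\lesssim\Big(\int_0^t\|\varphi^s\|_2^2z(s)^2\,\dd s\Big)^{p/2}+\e^{p-2}\int_0^t\|\varphi^s\|_2^2z(s)^p\,\dd s .
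\end{equation}

\emph{Moments.} Put $K=\sup_{t\leq T_1}\hat t^{1/4}z(t)$, so that $\e z(s)\leq\e^{1/2}K$. By \eqref{eq:HK1} and \eqref{eq:harnack}, we have $P_tY_0\lesssim\hat t^{-1/4}$. Insert $\|\varphi^s\|_2\lesssim u^{-1/4}$ and $\|\nabla\varphi^s\|_2\lesssim u^{-3/4}$ into \eqref{eq:Ep} and \eqref{eq:Mp}. This gives $K\lesssim1+(T_1^{1/16}+\e^{1/4})K$, so $K\lesssim1$ for small $T_1$. Iterating with the Markov property, we get $z\lesssim1$ on $[\delta/4,T]$.

\emph{Decay at the boundary.} Restart \eqref{eq:duhamel} at time $\delta/4$. Interpolating in \eqref{eq:HK1} and using the semigroup property, we get
\begin{equation}\label{eq:interp}
\|\varphi^s\|_2\lesssim\ell^{1/4}u^{-3/8},\qquad\|\nabla\varphi^s\|_2\lesssim\ell^{1/4}u^{-7/8}.
\end{equation}
Here $\ell=d_x$ for a single kernel, and $\ell=N^{-1}|x-x'|$ for a difference. With \eqref{eq:Ep} and \eqref{eq:Mp}, the first case gives $\|Z_{t,x}\|_{L^p(\Omega)}\lesssim d_x^{1/4}$ on $[\delta/2,T]$.

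\emph{Increments.} Restart at time $\delta/2$. At the endpoints we now have $\|W_s\|_{L^p(\Omega)}\lesssim N^{-1/8}$. By \eqref{eq:HK2}, the last term of \eqref{eq:duhamel} is then $O(N^{-1/8}\log N)$ in $L^p(\Omega)$. The second case of \eqref{eq:interp} gives the spatial bound $\ell^{1/4}+N^{-1/9}$.

Restarting at time $t$ gives $\|Y_{t+h,x}-P_hY_t(x)\|_{L^p(\Omega)}\lesssim h^{1/4}+N^{-1/9}$. In time $h$, the maximal macroscopic displacement of the walk has second moment $O(h)$, and the walk can be killed only at an endpoint. So the two bounds already proved give $\|P_hY_t(x)-Y_{t,x}\|_{L^p(\Omega)}\lesssim h^{1/8}+N^{-1/9}$. It remains to recall that $Y=(1+O(\e))Z$.
\end{proof}

\begin{corollary}\label{cor:tight}
In the setting of Theorem \ref{thm:main}, $Z^N$ is tight in $D([\delta,T],C[0,1])$. Every limit point is continuous and vanishes at $X=0$ and $X=1$. Moreover, $\E\|Z_T\|_2^2\lesssim1$ for each fixed $T>0$.
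\end{corollary}

\begin{proof}
By Lemma \ref{lem:initial}, the norm $\|Z_s\|_2$ is bounded in $L^2(\Omega)$ at each small $s>0$. Condition on time $s$, divide by this norm, and apply Lemma \ref{lem:holder}.

Kolmogorov's chaining argument controls the oscillation down to scale $N^{-1}$. A union bound, with $p$ large, controls it from there down to a time grid of mesh $N^{-4}$. The total jump rate is $O(N^3)$, so with high probability no grid interval contains more than ten jumps. Each jump changes $\log Z$ by $O(\e)$.
\end{proof}

\section{Local Equilibrium}\label{sec:LE}

Let $\mathbb P^s$ be the product measure on $\{\pm1\}^\Z$ with mean spin $s$. Let $\mathfrak m^N$ be the law of the configuration $\eta_t$ seen from $x$, where $(t,x)$ is uniform in $[0,T]\times\{1,\dots,N\}$.

\begin{prop}\label{prop:LE}
For any initial configurations, $\mathfrak m^N\to\mathbb P^0$ weakly.
\end{prop}

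\begin{proof}
Every limit point $\mathfrak m$ is shift invariant. For a local function $f$, we have $\E\int_0^TL\tau^xf\,\dd t=O(N^{-2})$, and $L\tau^xf=\tau^xSf+O(\e)$ away from the ends. So $\mathfrak m$ is invariant for $S$. The invariant measures of irreducible, translation-invariant symmetric exclusion on $\Z$ are the mixtures of product Bernoulli measures \cite[Section VIII.1]{L}. Thus $\mathfrak m=\int\mathbb P^s\,\varpi(\dd s)$ for some probability measure $\varpi$.

For $m\leq x\leq N-m$, we have
\[
LH_x=\sum_{y\leq x<z}\big(\alpha_{z-y}(\eta_y-\eta_z)+\e\gamma_{z-y}(1-\eta_y\eta_z)\big).
\]
The first part telescopes when summed over $x$. Let $\Lambda_t$ be the average of $\log Z_{t,x}$ over these $x$. Then
\begin{equation}\label{eq:current}
\E(\Lambda_T-\Lambda_0)=\lambda NT\Big(\sum_kk\gamma_k\,\mathfrak m^N(\eta_0\eta_k)+O(\e)\Big).
\end{equation}
By Jensen's inequality and Corollary \ref{cor:tight}, $\E\Lambda_T$ is bounded above. Our normalization gives $\max Z_0\gtrsim1$, so $\Lambda_0\geq-C\sqrt N$. Dividing \eqref{eq:current} by $N$ and passing to the limit gives $\gamma\int s^2\,\varpi(\dd s)\leq0$. Hence $\varpi=\delta_0$.
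\end{proof}

\begin{corollary}\label{cor:replace}
Let $f\in\cA$, let $j\in\{1,2\}$, and let $\varphi$ sample a continuous function. Uniformly in $t\in[\delta,T]$,
\[
\int_\delta^t\big\langle Z_s^j\,(\tau^xf-\mathbb P^0(f)),\varphi\big\rangle\,\dd s\longrightarrow0\qquad\text{in probability.}
\]
\end{corollary}

\begin{proof}
By Corollary \ref{cor:tight}, $\sup_{s\in[\delta,T]}\max_xZ_{s,x}$ is tight. Over a fixed number $\ell$ of sites, $Z^j\varphi$ changes by $o(1)\max Z^j$. So we may replace $f$ by $f_\ell=\ell^{-1}\sum_{y<\ell}\tau^yf$. By Proposition \ref{prop:LE}, the expected space-time average of $|\tau^xf_\ell-\mathbb P^0(f)|$ tends to $\mathbb P^0|f_\ell-\mathbb P^0(f)|$. This vanishes as $\ell\to\infty$, by the ergodic theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Tightness is Corollary \ref{cor:tight}. Let $\bZ$ be a limit point on $(0,\infty)\times[0,1]$. We first identify its dynamics and then its initial data.

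\subsection{Step I: The Martingale Problem}
Take $\varphi_x=\psi_k(x/N)$ in \eqref{eq:mSHE}, where $\psi_k(X)=\sin k\pi X$, and work on $[\delta,T]$.
\begin{itemize}
\item The $W$ terms vanish, because $\varphi_0=\varphi_N=0$.
\item We have $\Delta\varphi=-k^2\pi^2\varphi+o(1)$ in the interior and $\Delta\varphi=O(N)$ at the endpoints. So
\[
\langle\sigma Y+\e F,\Delta\varphi\rangle=-\sigma k^2\pi^2\langle Z,\varphi\rangle+O(Z_{t,0}+Z_{t,N})+o(1)\max Z .
\]
Both errors vanish in the limit, by Corollary \ref{cor:tight}.
\item The $B$ and $B'$ terms are $O(\e\max Z)$.
\item The limits of $r_0$ and $r_1$ have mean zero under $\mathbb P^0$. So their time integrals vanish, by Corollary \ref{cor:replace}.
\item We have $\mathbb P^0(\mathfrak v)=2\sigma\lambda^2=\beta^2$. So \eqref{eq:bracket}, Corollary \ref{cor:replace} and polarization identify the brackets.
\end{itemize}
After multiplication by a compactly supported continuous function of $\|Z_{\delta/2}\|_2$, all terms are uniformly integrable by Lemma \ref{lem:holder}. So we may pass to the limit. The processes
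\[
\mathbf M^k_t=\langle\bZ_t,\psi_k\rangle+\sigma k^2\pi^2\int_\delta^t\langle\bZ_s,\psi_k\rangle\,\dd s
\]
are continuous martingales on $[\delta,\infty)$, with $\dd\langle\mathbf M^k,\mathbf M^l\rangle_t=\beta^2\langle\bZ_t^2,\psi_k\psi_l\rangle\,\dd t$.

By the martingale representation theorem, used as in \cite{KS,BG}, an extension of the probability space carries a white noise $\xi$ with $\dd\mathbf M^k=\beta\int\bZ\psi_k\,\xi$. Expanding in the basis $(\psi_k)$, we obtain for all $0<\delta<t$
\begin{equation}\label{eq:fromdelta}
\bZ_t(X)=\int_0^1\mathbf P_{t-\delta}(X,Y)\bZ_\delta(Y)\,\dd Y+\beta\int_\delta^t\!\!\int_0^1\mathbf P_{t-s}(X,Y)\bZ_s(Y)\,\xi(\dd s,\dd Y).
\end{equation}

\subsection{Step II: The Initial Data}
By Fatou's lemma and Lemma \ref{lem:initial}, we have $\E\|\psi\bZ_t\|_2^2\lesssim t^{-3/4}$, which is integrable at $0$. Since $|\psi_k|\leq k\psi$, each $\langle\bZ_t,\psi_k\rangle$ converges almost surely as $t\downarrow0$.

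The functions $\psi_k/\psi$ span the polynomials in $\cos\pi X$, which are dense in $C[0,1]$. So the measures $\psi\bZ_t\,\dd X$ converge weakly to a random measure $\tilde\mu$. It is measurable at time $0+$, and hence independent of $\xi$. Letting $\delta\downarrow0$ in \eqref{eq:fromdelta} gives \eqref{eq:mild} with initial datum $\tilde\mu$.

To compare $\tilde\mu$ with $\mu$, let $\chi\geq0$ be smooth and constant near each endpoint. Consider the test functions
\[
\varphi^-=\psi\chi,\qquad\varphi^+=(\psi+\pi\kappa^{-1}\e)\chi .
\]
At the endpoints we have $\varphi^-=0$ and $\Delta\varphi^-\geq0$, while $\varphi^+\geq0$ and $\Delta\varphi^+\leq0$. Recall that $\sigma Y+\e F>0$ and $W\geq0$. So in \eqref{eq:mSHE} the drift is at least $-C_\chi\|Z_t\|_2$ for $\varphi^-$, and at most $C_\chi\|Z_t\|_2$ for $\varphi^+$. Both brackets have density $O(\|dZ_t\|_2^2)$. Lemma \ref{lem:initial} therefore gives
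\[
\langle Y_t,\varphi^-\rangle\geq\langle Y_0,\varphi^-\rangle-\mathrm{Err},\qquad\langle Y_t,\varphi^+\rangle\leq\langle Y_0,\varphi^+\rangle+\mathrm{Err},\qquad\E|\mathrm{Err}|\lesssim_\chi t^{1/8}.
\]

If $\chi$ vanishes near the endpoints, then $\langle Y_0,\varphi^\pm\rangle\to\mu(\chi)$. In general, we have
\[
\langle Y_0,\varphi^+\rangle\leq C\mu^N(\chi),\qquad\langle Y_0,\varphi^-\rangle\geq C^{-1}\mu^N(\chi),
\]
with $C$ independent of $\chi$ once $N$ is large. For the second bound, note that $Z_0$ varies by a bounded factor on the first and last $\e^{-1}$ sites, where the average of $\psi$ is of order $\e$. On the other sites, $\psi\gtrsim\e$.

Now let $N\to\infty$ and then $t\downarrow0$. We obtain $\tilde\mu=\mu$ on $(0,1)$ and $C^{-1}\mu\leq\tilde\mu\leq C\mu$. By Lemma \ref{lem:wellposed}, $\bZ=\bZ^{\tilde\mu}$. This proves (1).

In case (2) we have $\tilde\mu=\mu$, and in case (3) $\tilde\mu$ is a positive multiple of $\mu$. The remaining claims follow from linearity and from the positivity in Lemma \ref{lem:positive}. \qed

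\section{Proofs of Theorem \ref{thm:stat} and Proposition \ref{prop:sharp}}\label{sec:stat}

\subsection{Steady States}
We use a contraction of Birkhoff type. This idea goes back to Sinai \cite{S} for the Burgers equation, and it was developed for the periodic KPZ equation in \cite{R}. With Dirichlet conditions we apply it to $\bU=\bZ/\psi$.

\begin{proof}[Proof of Theorem \ref{thm:stat}]
Let $\bU$ and $\bU'$ be driven by the same noise, and started from probability measures $\mu$ and $\mu'$. Let $a_n$ and $b_n$ be the minimum and maximum of $\bU_n/\bU'_n$ on $[0,1]$. By comparison, $a_n$ increases and $b_n$ decreases. The functions
\[
V=\bU_n-a_n\bU'_n,\qquad V'=b_n\bU'_n-\bU_n
\]
are nonnegative, and $V+V'=(b_n-a_n)\bU'_n$.

Evolve both for one unit of time, obtaining $V_1$ and $V'_1$. By Lemma \ref{lem:positive}, there is a deterministic $c>0$ such that, with conditional probability at least $1/2$,
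\[
c\int\psi^2V\leq V_1\leq c^{-1}\int\psi^2V\qquad\text{on }[0,1],
\]
and the same bounds hold for $V'$.

Suppose this event occurs and $\int\psi^2V\geq\int\psi^2V'$. Then $V_1\geq c^2V'_1$, so $V_1\geq\frac12c^2(b_n-a_n)\bU'_{n+1}$. Hence $a_{n+1}\geq a_n+\frac12c^2(b_n-a_n)$. In the opposite case, $b_n$ decreases by the same amount.

Lemma \ref{lem:positive} also shows that $b_1/a_1$ is tight, uniformly in $\mu$ and $\mu'$. Therefore $b_n/a_n\to1$ in probability, uniformly in $\mu$ and $\mu'$.

By the Markov property and Lemma \ref{lem:positive}, the laws of $\bX^\mu_t/\psi$ for $t\geq1$ are tight among positive continuous functions on $[0,1]$. The law of $\bX^\mu_{t+s}$ is a mixture of laws of $\bX^{\mu'}_t$. So the laws of $\bX^\mu_t$ form a Cauchy family, and they converge, uniformly in $\mu$, to a single law $\Pi$. Under $\Pi$, the function $\bX/\psi$ is continuous and positive. The law $\Pi$ is invariant because $\bZ^\mu$ is continuous in $\mu$ (Lemma \ref{lem:wellposed}). Uniform convergence shows that there is no other invariant law.

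For \eqref{eq:forget}, fix $t$ and choose initial configurations that realize the $\limsup$. By Theorem \ref{thm:main}(1), along a subsequence $X^N_t$ converges to $\bX^{\tilde\mu}_t$, where $\tilde\mu\neq0$ is independent of the noise. So the $\limsup$ is at most $\sup_\mu|\E F(\bX^\mu_t)-\Pi(F)|$, which tends to zero as $t\to\infty$.

Averaging over $\pi^N$ shows that $X^N\to\Pi$ under $\pi^N$. In particular, $\mu^N$ converges in law to a measure without atoms. The last claim follows from Theorem \ref{thm:main}(2) and the Skorokhod representation theorem.
\end{proof}

\subsection{Stationary Currents}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Under Assumption \ref{ass}, the computation that led to \eqref{eq:current} gives
\[
J_N=1-\gamma^{-1}\sum_kk\gamma_k\,\mathfrak m^N(\eta_0\eta_k)+O(\e),
\]
where the process starts from $\pi^N$. This tends to $1$ by Proposition \ref{prop:LE}.

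For the second claim, fix $0<a<a'<\lambda(1-2\rho)$. By Lemma \ref{lem:boundary}, we can choose $g_-$ with $\lambda(w_-+L^0_-g_-)<-\sigma a'$. Apply Proposition \ref{prop:mSHE} with $\kappa=0$ and $g_+=0$ to
\[
\varphi_x=\sinh\big(a\e(\lfloor K/\e\rfloor-x)_+\big),
\]
where $K$ is so large that $a\coth(aK)<a'$. Put $\Phi=\langle Y,\varphi\rangle$. Since $Z$ varies by a bounded factor on the support of $\varphi$, we have $\Phi\asymp\e Z_0$, where $Z_0$ is the value at $x=0$.

For $x\geq1$ we have $\Delta\varphi\geq a^2N\varphi$. At $x=0$, the Laplacian and $W$ terms together contribute at least
\[
\e^{-1}\sigma\big(a'-a\coth(aK)-o(1)\big)Z_0\varphi_0\geq0 .
\]
Also $\mathscr E(\varphi)=O(\sqrt N\,\Phi)$, the bracket density is $O(\sqrt N\,\Phi^2)$, and the jumps of $\Phi$ are $o(\Phi)$. So the drift of $\log\Phi$ is at least $\sigma a^2N-C\sqrt N$.

The difference $\log\Phi-\log Z_{t,m}$ is a function of $\eta_t$. Hence, in stationarity, the mean drift of $\log\Phi$ is $\nu_N-\lambda\gamma NJ_N$. Since $\lambda\gamma=\sigma\lambda^2$, this gives $\liminf_N(1-J_N)\geq a^2/\lambda^2$. Now let $a\uparrow\lambda(1-2\rho)$.
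\end{proof}

\appendix

\section{Two Poisson Equations}

Modulo translation, two particles are described by their gap $y\geq1$, and three particles by their gaps $(y_1,y_2)$. In both cases $\bar S$ is symmetric with respect to counting measure, and it is bounded on $\ell^1$.

\begin{lemma}\label{lem:two}
For two particles, let $f$ be finitely supported with $\sum f=0$. Then $\bar Sg=-f$ has an exponentially decaying solution.
\end{lemma}

\begin{proof}
Let $\partial g(y)=g(y+1)-g(y)$. Writing each increment in the Dirichlet form of $\bar S$ as a sum of unit increments gives $\bar S=-\partial^*\mathsf M\partial$. Here $\mathsf M$ is a symmetric banded matrix with $2\alpha_1\leq\mathsf M\leq C$.

Since $\sum f=0$, we have $f=\partial^*f'$ with $f'$ finitely supported. The Neumann series for $\mathsf M^{-1}$ converges geometrically, and its $n$-th term has bandwidth $O(n)$. So $v=\mathsf M^{-1}f'$ decays exponentially. Take $g(y)=-\sum_{i\geq y}v(i)$.
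\end{proof}

\begin{lemma}\label{lem:three}
For three particles, suppose that $f(y_1,y_2)=-f(y_2,y_1)$ and that $f$ decays exponentially. Then $\bar Sg=-f$ has a solution in $\ell^1$.
\end{lemma}

\begin{proof}
Let $\mathfrak t$ be the hitting time of $\{y_1=y_2\}$. The gap process is invariant under swapping its coordinates. So the paths with $\mathfrak t\leq t$ contribute to $e^{t\bar S}f$ a function that is both symmetric and antisymmetric, and hence zero. Therefore
\[
\|e^{t\bar S}f\|_{\ell^1}\leq\sum_y|f(y)|\,\mathbb P_y(\mathfrak t>t).
\]
We show that $\E_y\mathfrak t\lesssim|y|^2$. Then $g=\int_0^\infty e^{t\bar S}f\,\dd t$ is the required solution.

Let $V$ be the symmetric function that equals $(2y_1+y_2)^2-6y_2^2$ for $y_1\geq y_2$. Then $V\asymp|y|^2$. In terms of the positions $x_1<x_2<x_3$, this formula reads
\[
V=(x_2+x_3-2x_1)^2-6(x_3-x_2)^2,
\]
which is symmetric in $x_2$ and $x_3$. If $y_1-y_2>2m$, the same formula holds after any one jump.

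Independent walks would give $V$ the drift $\sigma(12-24)=-12\sigma$. When $y_2=k\leq m$, exclusion suppresses two jumps, whose increments add up to $14k^2>0$. Hence $\bar SV\leq-12\sigma$ outside the strip $\Sigma=\{|y_1-y_2|\leq2m\}$. So the mean time to reach $\Sigma$ is at most $V/(12\sigma)$, and the mean of $V$ does not increase on the way.

From $\Sigma$, at most $2m$ outward unit jumps of an outer particle lead to the diagonal. So $\mathbb P_y(\mathfrak t\leq1)\geq c>0$ on $\Sigma$. In unit time, $V$ changes by $O(\sqrt V)$ in mean. Hence, on $\Sigma$,
\[
\E_y\big[V(y(1));\,\mathfrak t>1\big]\leq(1-c/2)V(y)+C .
\]
Run the process in cycles, each of which waits for $\Sigma$ and then continues for one unit of time. Let $v_n$ be the mean of $V$ at the start of cycle $n$, restricted to the event that $\mathfrak t$ has not yet occurred. Then $v_{n+1}\leq(1-c/2)v_n+C(1-c)^n$. Therefore
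\[
\E_y\mathfrak t\lesssim\sum_n\big(v_n+(1-c)^n\big)\lesssim V(y).\qedhere
\]
\end{proof}

\section{The Dirichlet Stochastic Heat Equation}\label{sec:SHE}

Put $\mathbf G_t(X,Y)=\mathbf Q_t(X,Y)\psi(Y)^2$. For $\bU=\bZ/\psi$, equation \eqref{eq:mild} becomes
\begin{equation}\label{eq:U}
\bU_t(X)=\int\mathbf Q_t(X,Y)\,\mu(\dd Y)+\beta\int_0^t\!\!\int_0^1\mathbf G_{t-s}(X,Y)\bU_s(Y)\,\xi(\dd s,\dd Y),
\end{equation}
which makes sense for all $X\in[0,1]$. An initial function $\bU_0=f$ corresponds to $\mu=\psi^2f\,\dd Y$. For $t\leq T$, the method of images gives the classical bound
\[
\mathbf P_t(X,Y)\lesssim t^{-1/2}\big(1\wedge\psi(X)\psi(Y)/t\big)e^{-|X-Y|^2/(Ct)},
\]
with a matching lower bound when $|X-Y|\leq\sqrt t$. Together with the sine expansion, this gives, for $t\leq t'\leq T$,
\begin{equation}\label{eq:G}
\begin{gathered}
\mathbf Q_t\lesssim t^{-3/2},\qquad\|\mathbf G_t(X,\cdot)\|_2\lesssim t^{-1/4},\\
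\|\mathbf G_t(X,\cdot)-\mathbf G_{t'}(X',\cdot)\|_2\lesssim\big(|X-X'|+|t-t'|\big)t^{-2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:wellposed}
Equation \eqref{eq:mild} has a unique solution in the class of Definition \ref{def:SHE}. It is nonnegative, it is linear in $\mu$, and it is continuous in probability under weak convergence of $\mu$. For some H\"older exponent, the H\"older norm of $\bU^\mu$ on $[\delta,T]\times[0,1]$ has all moments bounded, uniformly over probability measures $\mu$.
\end{lemma}

\begin{proof}
Let $a(t)^2=\int\psi(Y)^2\|\bZ_t(Y)\|_{L^p(\Omega)}^2\,\dd Y$. The second bound in \eqref{eq:G} says that $\|\psi\mathbf P_t(\cdot,Y)\|_2\lesssim\psi(Y)t^{-1/4}$. So the first term of \eqref{eq:mild} contributes $O(t^{-1/4})$ to $a(t)$. The second contributes at most a constant times $(\int_0^t(t-s)^{-1/2}a(s)^2\,\dd s)^{1/2}$.

Picard iteration in the norm $\sup_tt^{3/8}a(t)$ gives existence, uniqueness and linearity, as well as $a(t)\lesssim t^{-1/4}$. The first term of \eqref{eq:mild} is weakly continuous in $\mu$ in this norm, so the solution is too.

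Next, split the integral in \eqref{eq:U} at $t/2$. For $z(t)=\sup_X\|\bU_t(X)\|_{L^p(\Omega)}$, we get
\[
z(t)^2\lesssim t^{-3}+t^{-3}\int_0^{t/2}a(s)^2\,\dd s+\int_{t/2}^t(t-s)^{-1/2}z(s)^2\,\dd s .
\]
Applied along the Picard iterates, this gives $z(t)\lesssim t^{-3/2}$. Interpolating the last two bounds in \eqref{eq:G} and applying Kolmogorov's criterion gives the H\"older estimate.

For $\mu=\delta_Y$ with $0<Y<1$, Section \ref{sec:proof} exhibits $\bZ^\mu$ as the limit of $Z^N\geq0$ started from a step configuration. That argument uses only uniqueness from this appendix. Nonnegativity for general $\mu$ follows by linearity and continuity.
\end{proof}

Linearity and nonnegativity give the comparison principle. The next proof adapts Mueller's argument \cite{M} so that it works up to the boundary.

\begin{lemma}\label{lem:positive}
Let $0<t_0<t_1$. The supremum of $\bU^\mu$ over $[t_0,t_1]\times[0,1]$ and the reciprocal of its infimum are finite almost surely. They are tight, uniformly over probability measures $\mu$.
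\end{lemma}

\begin{proof}
The supremum is controlled by Lemma \ref{lem:wellposed}. For initial functions $0\leq f\leq1$, the same estimates bound all moments of the H\"older norm of the stochastic integral in \eqref{eq:U} down to time $0$, where it vanishes. Hence, for every $c>0$,
\begin{equation}\label{eq:short}
\mathbb P\Big(\sup_{t\leq h}\|\bU^f_t-\mathbf G_tf\|_\infty>c\Big)\lesssim_ch^2 .
\end{equation}

First take $f=\mathbf 1_I$, where $I$ is a compact interval of positive length in $(0,1)$. Let $n$ be large and $h=t_0/n$. Let $I_j$ be the $j/n$-neighborhood of $I$ in $[0,1]$. For $X\in I_{j+1}$, consider the points $Y$ at distance between $\sqrt h/2$ and $\sqrt h$ from $X$, in the direction of the midpoint of $I$. They lie in $I_j$, and they satisfy $\psi(Y)\gtrsim\psi(X)\vee\sqrt h$. So the lower bound on $\mathbf P_h$ gives $\mathbf G_h\mathbf 1_{I_j}\geq2c$ on $I_{j+1}$, with $c>0$ independent of $j$ and $n$.

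By \eqref{eq:short}, comparison and the Markov property, $\bU^f_{t_0}\geq c^n$ on $[0,1]$ outside an event of probability $O(nh^2)$. Since $\mathbf G_t1=e^{-\sigma\pi^2t}$, another $O(n)$ applications of \eqref{eq:short} keep $\bU^f$ positive until time $t_1$. The total failure probability is $O(1/n)$. Thus $\bU^f$ is almost surely positive on $(0,\infty)\times[0,1]$.

Now let $\mu$ be any probability measure, and let $\delta>0$. The variable $\int\psi^2\bU^\mu_s$ has mean $e^{-\sigma\pi^2s}$ and variance $O(s^{1/2})$. Choose $s<t_0$, independent of $\mu$, so that this variable exceeds $1/2$ with probability at least $1-\delta$. On that event, $\max\bU^\mu_s\geq1$.

By the uniform H\"older bound, with probability at least $1-2\delta$ we then have $\bU^\mu_s\geq\frac12\mathbf 1_I$, where $I$ belongs to a finite family of intervals that does not depend on $\mu$. Comparison with the previous case completes the proof.
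\end{proof}

\section{Index for Notation}\label{sec:notation}
\begin{itemize}
\item We write $a\lesssim b$ if $a\leq Cb$, and $a\asymp b$ if also $b\lesssim a$. Constants may depend on the rates and on fixed parameters such as $T$, $\delta$ and $p$. They never depend on $N$ or on the configuration.
\item On $\{0,\dots,N\}$ we set $\langle f,\varphi\rangle=N^{-1}\sum_xf_x\varphi_x$, and $\|\cdot\|_q$ is the corresponding $L^q$ norm. The same symbols denote integrals on $[0,1]$. Moments of random variables are written $\|\cdot\|_{L^p(\Omega)}$.
\item We set $\nabla\varphi_x=N(\varphi_x-\varphi_{x-1})$ for $x\geq1$, and $\nabla\varphi_0=0$. A function on $[0,1]$ is sampled at the points $x/N$.
\item In an expression such as $\langle Z\tau^xf,\varphi\rangle$, the letter $x$ is the summation variable. When time is suppressed, as in $Z_x$, the subscript is the site. The symbols $Z_t$ and $Y_t$ denote the profiles at time $t$.
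\end{itemize}

\begin{thebibliography}{99}
\bibitem{BBS} G. Barraquand, O. Blondel, M. Simon. Weakly asymmetric facilitated exclusion process. arXiv:2301.04689.
\bibitem{BLD} G. Barraquand, P. Le Doussal. Steady state of the KPZ equation on an interval and Liouville quantum mechanics. \emph{Europhys. Lett.} 137 (2022).
\bibitem{BG} L. Bertini, G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{CK} I. Corwin, A. Knizel. Stationary measure for the open KPZ equation. \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{CS} I. Corwin, H. Shen. Open ASEP in the weakly asymmetric regime. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{DT} A. Dembo, L.-C. Tsai. Weakly asymmetric non-simple exclusion process and the Kardar-Parisi-Zhang equation. \emph{Comm. Math. Phys.} 341 (2016).
\bibitem{DEHP} B. Derrida, M. Evans, V. Hakim, V. Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. \emph{J. Phys. A} 26 (1993).
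\bibitem{E} C. Erignoux. Hydrodynamic limit of boundary driven exclusion processes with nonreversible boundary dynamics. arXiv:1712.04877.
\bibitem{ELX} C. Erignoux, C. Landim, T. Xu. Stationary states of boundary driven exclusion processes with nonreversible boundary dynamics. \emph{J. Stat. Phys.} 171 (2018).
\bibitem{G} J. G\"artner. Convergence towards Burgers' equation and propagation of chaos for weakly asymmetric exclusion processes. \emph{Stochastic Process. Appl.} 27 (1988).
\bibitem{GJ} P. Gon\c{c}alves, M. Jara. Stochastic Burgers equation from long range exclusion interactions. \emph{Stochastic Process. Appl.} 127 (2017).
\bibitem{GPS} P. Gon\c{c}alves, N. Perkowski, M. Simon. Derivation of the stochastic Burgers equation with Dirichlet boundary conditions from the WASEP. \emph{Ann. H. Lebesgue} 3 (2020).
\bibitem{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56 (1986).
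\bibitem{KS} N. Konno, T. Shiga. Stochastic partial differential equations for some measure-valued diffusions. \emph{Probab. Theory Related Fields} 79 (1988).
\bibitem{Kr} J. Krug. Boundary-induced phase transitions in driven diffusive systems. \emph{Phys. Rev. Lett.} 67 (1991).
\bibitem{L} T. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{M} C. Mueller. On the support of solutions to the heat equation with noise. \emph{Stochastics Stochastics Rep.} 37 (1991).
\bibitem{PSV} G. Papanicolaou, D. Stroock, S. R. S. Varadhan. Martingale approach to some limit theorems. Duke Univ. Math. Ser. III (1977).
\bibitem{P} S. Parekh. The KPZ limit of ASEP with boundary. \emph{Comm. Math. Phys.} 365 (2019).
\bibitem{P2} S. Parekh. Positive random walks and an identity for half-space SPDEs. \emph{Electron. J. Probab.} 27 (2022).
\bibitem{PS} V. Popkov, G. Sch\"utz. Steady-state selection in driven diffusive systems with open boundaries. \emph{Europhys. Lett.} 48 (1999).
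\bibitem{R} T. Rosati. Synchronization for KPZ. \emph{Stoch. Dyn.} 22 (2022).
\bibitem{SY} D. Schmid, Z. Yang. Stationary measures of the open KPZ equation: a short proof. arXiv:2610.37618.
\bibitem{S} Ya. Sinai. Two results concerning asymptotic behavior of solutions of the Burgers equation with force. \emph{J. Stat. Phys.} 64 (1991).
\bibitem{Y} K. Yang. KPZ equation from non-simple variations on open ASEP. \emph{Probab. Theory Related Fields} 183 (2022).
\bibitem{YLR} K. Yang. Kardar-Parisi-Zhang equation from long-range exclusion processes. arXiv:2002.05176.
\bibitem{YB} K. Yang. KPZ equation from open ASEP with general boundary asymmetry. arXiv:2507.11537.
\end{thebibliography}

\end{document}
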